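\documentclass[a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{Def}[thm]{Definition}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{ex}[thm]{Example}
\newcommand{\W}{\mathcal{W}}
\newcommand{\Z}{\mathcal{Z}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\T}{\mathbf{T}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\ot}{\otimes}

\begin{document}

\title[Classification of finite group actions]{Classification of arbitrary finite group actions on nuclear C$^*$-algebras up to $\Z$-stability}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
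We classify all actions of a finite group on separable nuclear C$^*$-algebras, up to cocycle conjugacy after tensoring with the trivial action on $\Z\ot\K$. The actions need not be outer or have any Rohlin type property, and the algebras need not be simple, unital or in the UCT class. The invariant consists of the trace cones of the twisted crossed products by subgroups, a version of equivariant $KK$-theory that respects the ideals of these crossed products, and a pairing. After tensoring with the Razak-Jacelon algebra, the system of cones alone is a complete invariant.
\end{abstract}
\maketitle

\section{Introduction}
An action of a group on a C$^*$-algebra is called \textit{$\Z$-stable} if it absorbs the trivial action on the Jiang-Su algebra $\Z$. Neither $K$-theory nor traces detect a tensor factor $\Z$, so these are the actions that one can hope to classify by such invariants. In this paper we classify the $\Z$-stable actions of finite groups on separable stable nuclear C$^*$-algebras.

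Jones classified all finite group actions on the injective II$_1$ factor, outer or not, in \cite{Jo}. For C$^*$-algebras, Izumi classified actions with the Rohlin property and certain approximately representable actions in \cite{I}. Nawata carried both notions over to stably projectionless algebras in \cite{N1}, and used them to classify a class of symmetries of the Razak-Jacelon algebra $\W$. He later proved that strongly outer $\W$-absorbing actions of an amenable group on $\W$ are unique \cite{N2}, and classified outer $\W$-absorbing actions of finite groups on $\W$ \cite{N3}. Gabe and Szab\'o classified amenable outer actions on Kirchberg algebras in \cite{GS}. Recently Gardella classified strongly outer amenable actions of groups with the Haagerup property on unital simple stably finite nuclear $\Z$-stable algebras with the UCT in \cite{Gar}.

For non-simple algebras, Kirchberg classified the nuclear $\OO_\infty$-stable ones by ideal-related $KK$-theory (see \cite{G2}). Robert's conjecture, recalled in \cite{N1}, says that the trace cone of a separable nuclear algebra $A$ determines $A\ot\W\ot\K$. It was proved in \cite{O1}. Pagliero and Szab\'o classified $\OO_2$-stable amenable actions in \cite{PS}, assuming a strong form of outerness. Rigidity theorems for simple stably finite algebras without the UCT were obtained in \cite{S} and \cite{CDS}.

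A general action is neither free nor inner. The subgroup that acts by inner automorphisms in a factor representation depends on the representation, and so does its $2$-cocycle. Already the reflection of an interval lies outside all the results above on actions. To record this behaviour we use the trace cones of $(A\ot F)\rtimes G$ for all finite dimensional $G$-algebras $F$. They amount to finitely many cones and finitely many maps between them. The ideals of the same algebras give a refinement of $KK^G$. We show that these two invariants, with a pairing between them, classify arbitrary actions on $A$ after tensoring with $\Z\ot\K$ (Theorem \ref{thm:main}). The main step is a structure theorem: on the cone over $A$, and up to tracial equivalence, every action factors through the tensor product of a trivial action and a finite dimensional one (Theorem \ref{thm:fact}). In this sense every action is assembled from inner and Rohlin pieces.

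We use two theorems from the preprints \cite{O1} and \cite{O2}, which concern algebras without group actions. They are stated in Theorem \ref{thm:O}. Several ideas come from elsewhere. Finite dimensional test objects were used for AF actions in \cite{CHJ}. Comparison through rectangular Gaussian matrices is due to Haagerup and Thorbj{\o}rnsen \cite{HT1}, and Gaussian variables were applied to group actions in \cite{O3}. Two-coloured equivalence is from \cite{BBSTWW}, and the gluing of two cones is from \cite{TWW}. Section \ref{sec:KK} adapts arguments of \cite{LP}, \cite{Ph}, \cite{G1} and \cite{G2}.

The sections are arranged as follows. Section \ref{sec:pre} contains notation and quoted results. In Section \ref{sec:elem}, we study homomorphisms from elementary actions. In Section \ref{sec:fact}, we prove the structure theorem. In Section \ref{sec:W}, we classify all finite group actions after tensoring with $\W\ot\K$ (Theorem \ref{thm:W}), which is the equivariant form of Robert's conjecture. In Section \ref{sec:KK}, we introduce the refined $KK$-groups. In Section \ref{sec:Z}, we prove a rigidity theorem (Theorem \ref{thm:rigid}) and the main theorem, and deduce a classification up to conjugacy in the unital case (Corollary \ref{cor:unital}).

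\section{Preliminaries}\label{sec:pre}

\subsection{Notations}
Throughout, $G$ is a finite group, and a \textit{$G$-algebra} is a C$^*$-algebra with an action of $G$. Homomorphisms between $G$-algebras are equivariant, and unitary equivalences are implemented by invariant multiplier unitaries. An equivariant isomorphism is called a \textit{conjugacy}. The compact operators $\K$, the universal UHF algebra $\Q$, and $\Z$, $\W$, $\OO_n$, $C[0,1]$, $C(\mathbb T)$ carry the trivial action. Tensor products are minimal. We write $x=_\epsilon y$ for $\|x-y\|\le\epsilon$.

Put $\K_G=K(\ell^2(G))\ot\K$ with the action $\Ad(\lambda)\ot\id$. We call $A$ \textit{$G$-stable} if it is conjugate to $A\ot\K_G$. The actions on $A\ot\K$ and $B\ot\K$ are cocycle conjugate if and only if $A\ot\K_G$ and $B\ot\K_G$ are conjugate. If $V$ is a finite dimensional representation with a fixed unit vector, we regard $P$ as a corner of $P\ot K(V)$. When $P$ is $G$-stable, this corner is equivalent to $1$ in the invariant multipliers.

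Put $P^\infty=\ell^\infty(P)/c_0(P)$, and let $\phi^\infty$ be the map induced by $\phi$. If $P=P_0\ot\Q$, there are conjugacies $P\ot\Q\to P$ sending $x\ot1$ close to $x$ on a given finite set. Used coordinatewise, they give a homomorphism $(P\ot\Q)^\infty\to P^\infty$ with $x\ot 1\mapsto x$ on a given separable subalgebra. We refer to both operations as \textit{removing $\Q$}. The same applies to $\Z$ and $\OO_\infty$.

A \textit{partition of unity} in a $\sigma$-unital $G$-algebra is a sequence $f_n=(e_n-e_{n-1})^{1/2}$, where $(e_n)$ is an invariant approximate unit with $e_0=0$ and $e_{n+1}e_n=e_n$. It is \textit{quasicentral} for a separable set of multipliers if $\sum_n\|[f_n,x]\|<\infty$ for $x$ in a dense subset. Such partitions always exist.

\subsection{Traces}
Let $T(A)$ be the topological cone of all lower semicontinuous traces $A_+\to[0,\infty]$ \cite{ERS}. An ideal $I$ gives the trace $\tau_I$ that is $0$ on $I_+$ and $\infty$ elsewhere, and these are exactly the idempotents of $T(A)$.

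A \textit{quasitrace} means a lower semicontinuous $[0,\infty]$-valued $2$-quasitrace. Quasitraces are additive on commuting elements, and they are traces when the algebra is exact. They correspond to the functionals $d_\tau$ on the Cuntz semigroup by $\tau(x)=\int_0^\infty d_\tau((x-s)_+)ds$ (see \cite{ERS}). Suppose that $d_\tau(x)\le d_\tau(y)$ for all $\tau$. By \cite[Proposition 2.2.6]{R2},
\begin{equation}\label{eq:rob}
\text{for $x'\ll x$ and $t>1$ there are $m,n$ with $m<tn$ and $nx'\le my$.}
\end{equation}
In a $\Z$-stable algebra, almost unperforation \cite{Ro2} then gives $kx\le(k+1)y$ for all $k$.

\begin{Def}
For a $G$-algebra $A$ and a finite dimensional $G$-algebra $F$, put $A_F=(A\ot F)^G$. Let $\T(A)$ be the contravariant functor $F\mapsto T(A_F)$ on finite dimensional $G$-algebras and their (not necessarily unital) homomorphisms. An \textit{isomorphism} $\gamma:\T(B)\to\T(A)$ is a natural family of isomorphisms $\gamma_F$ of topological cones. A homomorphism $\phi:A\to B$ induces maps $\phi_F:A_F\to B_F$ and $\T(\phi):\T(B)\to\T(A)$.
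\end{Def}

\begin{ex}
We have $(A\ot\K_G)_F\cong((A\ot F)\rtimes G)\ot\K$. Every $F$ is a direct sum of algebras induced from projective representations of subgroups. Hence $\T(A\ot\K_G)$ is built from the finitely many cones $T(A\rtimes_\mu H)$, where $H\le G$ and $[\mu]\in H^2(H,\mathbb T)$.

Let $G=\mathbb Z_p$ with $p$ prime. Up to Morita equivalence, the only indecomposable $F$ are $\mathbb C$ and the functions on $G$. Decomposing bimodules into irreducible ones, we see that the invariant consists of $T(A)$ and $T(A\rtimes G)$, with the maps induced by the action, the dual action and the inclusions $A\subset A\rtimes G\subset M_p(A)$.
\end{ex}

For $\phi,\psi:A\to P$ we write $\phi\equiv\psi$ if $\tau\phi_F=\tau\psi_F$ for every $F$ and every quasitrace $\tau$ on $P_F$. This relation is preserved by tensoring with $\id_{K(V)}$, and hence with $\id_\Q$ by continuity of the Cuntz semigroup.

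\begin{lem}\label{lem:seq}
If $P=P_0\ot\Q$ and $\phi\equiv\psi$, then $\phi^\infty\equiv\psi^\infty$.
\end{lem}
\begin{proof}
Let $(x_n)$ be a bounded positive sequence in $A_F$. For all $k$ and $\epsilon>0$ we have $k[(\phi_F(x_n)-\epsilon)_+]\le(k+1)[(\psi_F(x_n)-\epsilon)_+]$. So $(\phi_F(x_n)-2\epsilon)_+\ot1_k=r_n^*(\psi_F(x_n)\ot1_{k+1})r_n$ with $(r_n)$ bounded. Thus $d_\tau((\phi_F(x_n))_n)\le d_\tau((\psi_F(x_n))_n)$ for every quasitrace on $(P_F)^\infty$. Symmetry finishes the proof.
\end{proof}

\subsection{Comparison of homomorphisms and central sequence algebras}
Let $A$ be separable, and let $\phi,\psi$ be homomorphisms from $A$ to $P$ or $P\ot\K$. We write $\phi\precsim\psi$ if there are invariant contractions $v_n$ with $v_n^*\psi(a)v_n\to\phi(a)$ for all $a$. In that case $\psi(a)v_n-v_n\phi(a)\to0$. We write $\phi\approx\psi$ if, in addition, $v_n\phi(a)v_n^*\to\psi(a)$. If the sequence can be replaced by a norm continuous path, we write $\phi\approx_{\rm as}\psi$. The unitaries
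\begin{equation}\label{eq:dil}
\begin{pmatrix}v&(1-vv^*)^{1/2}\\-(1-v^*v)^{1/2}&v^*\end{pmatrix}
\end{equation}
show that $\phi\approx\psi$ implies approximate unitary equivalence of $\phi\oplus0$ and $\psi\oplus0$. When $P=P_0\ot\K$ the zero summands can be omitted (see \cite[Section 3]{G1}).

For rational $t>0$, put $t\phi=\phi\ot r_t$, where $r_t\in\Q\ot\K$ is a projection of trace $t$. We call $\phi$ and $\psi$ \textit{tracially equivalent}, written $\phi\doteq\psi$, if $1\phi\precsim t\psi$ and $1\psi\precsim t\phi$ for all rational $t>1$. This relation does not change if both maps are tensored with $1_\Q$.

The relations $\precsim$, $\approx$ and $\doteq$ are transitive. They are preserved by direct sums, by composition on either side and by tensoring with an identity map. For maps into $P$, they hold in $P$ if they hold in $P^\infty$. We have $\phi\approx\psi\Rightarrow\phi\doteq\psi\Rightarrow\phi\equiv\psi$.

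Let $\F(\phi)$ be the quotient of $(P^\infty)^G\cap\phi(A)'$ by the annihilator of $\phi(A)$. This is the invariant part of Kirchberg's relative central sequence algebra. It is unital, and multiplication gives a homomorphism $\F(\phi)\ot_{\max}A\to P^\infty$. The two summands of $\phi\oplus\psi$ define projections $p,q\in\F(\phi\oplus\psi)$, and $n[p]\le m[q]$ if and only if $\phi^{\oplus n}\precsim\psi^{\oplus m}$. By \eqref{eq:rob},
\begin{equation}\label{eq:crit}
\text{if $\tau(p)=\tau(q)$ for every quasitrace $\tau$ on $\F(\phi\oplus\psi)$, then $\phi\doteq\psi$.}
\end{equation}

\subsection{The Razak-Jacelon algebra and quoted theorems}
The algebra $\W$ is simple, nuclear and $KK$-contractible. It has a unique tracial state $\tau_\W$ and no unbounded densely finite traces, and $\W\cong\W\ot\Q$ \cite{J}. Two homomorphisms $\W\to\W\ot\K$ that agree on the trace are approximately unitarily equivalent \cite{R1}. There is a continuous action $(s_t)_{t>0}$ of the multiplicative group on $\W\ot\K$ such that $s_t$ scales the trace by $t$ (\cite{KK}, \cite{R1}).

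For nuclear $A$, the map $\tau\mapsto\tau\ot\tau_\W$ identifies $T(A)$ with $T(A\ot\W)$, and traces determine the order of the Cuntz semigroup of $A\ot\W$ \cite[Theorem 5.1.2]{R2}. The corona algebra $M(\W)/\W$ is simple and purely infinite, and the trace identifies $K_0(M(\W))\cong K_0(M(\W)/\W)$ with $\mathbb R$ (see \cite{LN}).

\begin{thm}\label{thm:O}
Let $A$ and $B$ be separable nuclear C$^*$-algebras.\\
(i) (\cite{O1}) Every isomorphism of topological cones $T(B\ot\W\ot\K)\to T(A\ot\W\ot\K)$ is induced by an isomorphism of the algebras.\\
(ii) (\cite{O2}) The nuclear dimension of $A\ot\Z$ is at most one.
\end{thm}

Let $\ell_i,\ell_i'$ be the creation operators of a countable orthonormal basis on the full Fock space. They are isometries with orthogonal ranges. Let $\N$ be the unital C$^*$-algebra generated by the circular elements $c_i=\ell_i+\ell_i'^*$, with the trivial action. It is exact because it is contained in $\OO_\infty$.

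\begin{thm}\label{thm:quoted}
(i) (\cite{HT2}) There is a unital embedding $\N\to\Q^\infty$.\\
(ii) (\cite{Po}) Let $M_1\subset M_2$ be von Neumann algebras with a conditional expectation $E$ such that $E(x)\ge cx$ for some $c>0$ and all $x\geq0$. For each $x\in M_2$, the norm closed convex hull of $\{uxu^*\mid u\in U(M_1)\}$ meets $M_1'\cap M_2$.\\
(iii) (\cite[Corollary C]{CGSTW}) Let $D$ be a unital separable nuclear C$^*$-algebra with the UCT. Every morphism from the Elliott invariant of $D$ to that of $\Z$ which sends $\tau_\Z$ to a faithful trace is induced by a unital embedding.\\
(iv) (\cite{Ji}) A unital $\Z$-stable C$^*$-algebra is $K_1$-injective, and full projections over it with the same $K_0$-class are equivalent.
\end{thm}

\section{Elementary actions}\label{sec:elem}
We first show that a tensor factor $\W$ in the domain turns tracial equivalence into equivalence in norm.

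\begin{lem}\label{lem:W}
Let $A=A_0\ot\W$ be separable. If $\phi,\psi:A\to P$ and $\phi\doteq\psi$, then $\phi\ot1_\Q\approx\psi\ot1_\Q$.
\end{lem}
\begin{proof}
Consider the classes $p,q$ in the Murray-von Neumann semigroup of $\F((\phi\oplus\psi)\ot1_\Q)\ot\Q$, where we can multiply by positive rationals. Fix $N$ and put $\epsilon=1/(3N)$. For some $r$ we have $q=(1-\epsilon)p+r\le(1+\epsilon)p$. By induction, $(1-\epsilon)p+kr\le(1-\epsilon)p+2k\epsilon p$. Taking $k=3N$ gives $Nr\le p$. Hence, for some $r'$,
$$p=Nr+Nr',\qquad q=(N+\tfrac23)r+(N-\tfrac13)r'.$$
Thus $\phi\ot1$ and $\psi\ot1$ are equivalent, in a sequence algebra, to $\chi^{\oplus3N}\oplus\chi'^{\oplus3N}$ and $\chi^{\oplus(3N+2)}\oplus\chi'^{\oplus(3N-1)}$ for some homomorphisms $\chi,\chi'$.

Now $\chi^{\oplus n}=(\chi\ot\id_\K)\circ(\id_{A_0}\ot\id_\W^{\oplus n})$, and $\id_\W^{\oplus n}\approx s_n|_\W$. Since $\|s_n(w)-s_m(w)\|=\|w-s_{m/n}(w)\|$, the maps $\chi^{\oplus n}$ and $\chi^{\oplus m}$ are equivalent within a given tolerance on a given finite set once $m/n$ is close to $1$, uniformly in $\chi$. Let $N\to\infty$.
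\end{proof}

\begin{lem}\label{lem:nd}
Let $D$ be a separable C$^*$-algebra of nuclear dimension at most one. There are positive contractions $e^0,e^1\in D^\infty\cap D'$ with $(e^0+e^1)a=a$ for $a\in D$, and subalgebras $L_n^i\subset D$, each a quotient of the cone over a finite dimensional algebra, such that $C^*(e^i,e^iD)$ lies in the image of $\prod_nL_n^i$.
\end{lem}
\begin{proof}
The inclusion $D\to D^\infty$ is a sum of two completely positive maps $\Theta^i=(\Theta^i_n)_n$, where $\Theta_n^i$ is contractive with values in such an algebra $L^i_n$. Both are dominated by a homomorphism, so Arveson's Radon-Nikodym theorem gives $\Theta^i(ab)=a\Theta^i(b)=\Theta^i(a)b$. Let $(h_k)$ be an approximate unit, and put $e^i=(\Theta^i_n(h_{k(n)}))_n$ with $k(n)\to\infty$ slowly enough. Then $e^ia=\Theta^i(a)=ae^i$.
\end{proof}

\begin{pro}\label{pro:triv}
Let $G$ be trivial, and let $D$ be separable of nuclear dimension at most one. If $\phi,\psi:D\to P$ and $\phi\equiv\psi$, then $\phi\doteq\psi$.
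\end{pro}
\begin{proof}
We may assume $P=P_0\ot\Q$. A positive contraction $e\in D^\infty\cap D'$ defines elements $\phi(e)\le p$ and $\psi(e)\le q$ of $\F(\phi\oplus\psi)$. Call $e$ \textit{good} if
$$k[\phi((e-s)_+)]\le(k+1)[\psi((e-s')_+)]\qquad(k\in\mathbb N,\ 0<s'<s)$$
in the Cuntz semigroup of $\F(\phi\oplus\psi)$, and the same holds with $\phi,\psi$ exchanged. In that case every quasitrace agrees on $\phi(e)$ and $\psi(e)$. By \eqref{eq:crit} and additivity on commuting elements, it is enough to find two good elements whose sum acts as a unit on $D$.

First let $D=C_0(0,1]$. Write $1=g_0+g_1$ with continuous $1$-periodic functions $g_i\ge0$, each having exactly one zero per period. Let $(h_n)$ be an approximate unit with supports $[1/n,1]$, and put $e_n(t)=g_i(nt)h_n(t)$. Then $(e_n-s)_+$ is a finite orthogonal sum of functions $b$, each supported in an interval of length at most $1/n$. For each $b$ we have $k[\phi(b)]\le(k+1)[\psi(b)]$. Choose $w_b$ with $w_b^*w_b=(\phi(b)-1/n)_+\ot1_k$ and with $w_bw_b^*$ in the hereditary subalgebra of $\psi(b)\ot1_{k+1}$. The sums $\sum_bw_b$ are contractions. As $n\to\infty$ they intertwine $\phi^{\oplus k}$ and $\psi^{\oplus(k+1)}$, because the intervals shrink. Hence $(e_n)_n$ is good for $i=0,1$.

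The proposition follows for $D=C_0(0,1]\ot M_m$. Indeed, if $v$ is a contraction that works for $C_0(0,1]\ot e_{11}$, use $\sum_j(t\psi)(h_n\ot e_{j1})\,v\,(1\phi)(h_n\ot e_{1j})$. Taking direct sums, we obtain it for cones over all finite dimensional algebras.

In general, let $e=e^i$ be as in Lemma \ref{lem:nd}. Apply the last case to each $L_n^i$ and remove $\Q$. We get a contraction $v$ over $P^\infty$ with $v^*\psi^\infty(x)^{\oplus(k+1)}v=\phi^\infty(x)^{\oplus k}$ for $x\in C^*(e,eD)$. Then $w=v\,\phi^\infty((e-s)_+^{1/2})^{\oplus k}$ intertwines $\phi^{\oplus k}$ and $\psi^{\oplus(k+1)}$. Moreover $w^*w=\phi((e-s)_+)^{\oplus k}$ and $ww^*\le\psi((e-s)_+)^{\oplus(k+1)}$. So $e^0$ and $e^1$ are good.
\end{proof}

\begin{Def}
A $G$-algebra is \textit{elementary} if it has the form $D\ot F$, where $F$ is a finite dimensional $G$-algebra and $D$ is separable, nuclear and $\Z$-stable with the trivial action.
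\end{Def}

Let $F^\circ$ be the opposite of $F$, and let $V_F$ be $F$ with the Hilbert-Schmidt inner product. Right and left multiplication give a homomorphism $\mathrm{ev}:F^\circ\ot F\to K(V_F)$. Define invariant elements
$$e_F=\sum k^{-1}e_{ij}\ot e_{ji}^\circ\in F\ot F^\circ,\qquad v_F=\sum k^{-1/2}e_{ij}\ot e_{ji}\in F\ot V_F,$$
where the sums run over the matrix units of all blocks $M_k$ of $F$. Then $e_F$ is a projection, and a computation with matrix units gives
\begin{equation}\label{eq:zig}
v_F^*v_F=1,\qquad(\id\ot\mathrm{ev})(e_F\ot f)=v_Ffv_F^*\quad(f\in F).
\end{equation}
For $\eta:D\ot F\to P$ and $\kappa:D\to P_{F^\circ}$, define homomorphisms
\begin{align*}
\eta^\flat&:D\to P_{F^\circ},&\eta^\flat(d)&=(\eta\ot\id)(d\ot e_F),\\
\kappa^\sharp&:D\ot F\to P\ot K(V_F),&\kappa^\sharp&=(\id\ot\mathrm{ev})\circ(\kappa\ot\id_F).
\end{align*}
By \eqref{eq:zig}, we have $(\eta^\flat)^\sharp\approx\eta$ in $P\ot K(\mathbb C\oplus V_F)$.

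\begin{cor}\label{cor:elem}
If $\phi,\psi$ are homomorphisms on an elementary $G$-algebra and $\phi\equiv\psi$, then $\phi\doteq\psi$.
\end{cor}
\begin{proof}
The maps $\phi^\flat$ and $\psi^\flat$ agree on quasitraces. So $\phi^\flat\doteq\psi^\flat$ by Theorem \ref{thm:O} (ii) and Proposition \ref{pro:triv}. The operation $\sharp$ preserves $\precsim$, since a contraction $v$ can be replaced by the invariant contraction $(\id\ot\mathrm{ev})(v\ot1)$.
\end{proof}

\section{Factorization through elementary actions}\label{sec:fact}
In this section we fix a separable nuclear $G$-algebra $A=A_0\ot\Q$ and put $M=A^{**}$. We first factorize the inclusion $\iota:A\to M$, and then return from $M$ to $A$.

\begin{lem}\label{lem:circ}
Let $\phi,\psi:A\to P$, and let $p,q\in P^G$ be projections acting as units on $\phi(A)$ and $\psi(A)$, respectively. Suppose that for every finite $S\subset A$ and $\epsilon>0$ there are finitely many $v_i\in qP^Gp$ with
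$$\sum v_i^*v_i=_\epsilon p,\qquad\sum v_iv_i^*=_\epsilon q,\qquad\sum\|v_i\phi(a)-\psi(a)v_i\|^2\le\epsilon\quad(a\in S).$$
Then $\phi\ot1_\N\doteq\psi\ot1_\N$.
\end{lem}
\begin{proof}
Let $n<m$. Using distinct circular elements, form the $m\times n$ matrix $X$ with entries $X_{ab}=m^{-1/2}\sum_iv_i\ot c_{iab}$. Split it as $X=L+R^*$ according to $c=\ell+\ell'^*$. Then
$$L^*L=\Big(\sum v_i^*v_i\Big)\ot1_n,\qquad R^*R=\frac nm\Big(\sum v_iv_i^*\Big)\ot1_m.$$
For small $\epsilon$ it follows that $\|X\|\le3$ and $X^*X\ge\delta\,p\ot1_n$, where $\delta>0$ depends only on $n/m$. The same formulas, applied to $v_i\phi(a)-\psi(a)v_i$, give $X\phi(a)^{\oplus n}=_{2\sqrt\epsilon}\psi(a)^{\oplus m}X$ for $a\in S$. In $(P\ot\N)^\infty$ we obtain an exact invariant intertwiner that is bounded below on $p\ot1_n$. Its polar part shows $(\phi\ot1)^{\oplus n}\precsim(\psi\ot1)^{\oplus m}$. For the other direction, use the $v_i^*$.
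\end{proof}

\begin{lem}\label{lem:bidual}
There are an elementary $G$-algebra $D$, a finite dimensional representation $V$, and homomorphisms $\sigma:A\to D$ and $\eta:D\to M\ot K(V)$ such that $\eta\sigma\ot1_\N\doteq\iota^{\oplus|G|}\ot1_\N$.
\end{lem}
\begin{proof}
Let $\alpha$ denote the action on $M$, and let $u_g\in M\rtimes G$ be the implementing unitaries.

\textit{Step 1: the inner part.} Let $z(g)$ be the largest $\alpha_g$-invariant central projection on which $\alpha_g$ is inner. By polar decomposition, if $x\in M$ and $xu_g$ commutes with $M$, then $x\in Mz(g)$. Also $z(g)z(h)\le z(gh)$. Hence $1$ is a finite sum of central projections $z$, each with a subgroup $H$ such that $z\le z(g)$ for $g\in H$ and $zz(g)=0$ for $g\notin H$.

Choose unitaries $w_h\in Mz$ implementing $\alpha_h$ for $h\in H$. They define a $2$-cocycle with values in the centre of $Mz$. Since $H^2(H,\mathbb T)$ is finite, there is a Borel way to move every scalar cocycle by a coboundary into a fixed finite set. We apply it by Borel functional calculus and subdivide $z$. We obtain a finite partition $1=\sum_jz_j$ with subgroups $H_j$ as above, such that $\alpha|_{H_j}$ is implemented on $Mz_j$ by a projective representation with a scalar cocycle $\mu_j$.

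\textit{Step 2: the factorization.} Fix $j$ and drop it from the notation. Let $D_0=A\rtimes_\mu H$, with canonical unitaries $u_h'$. This algebra is nuclear and $\Q$-stable. With the action $\Ad(u')$ on $D_0$, the maps $A\subset D_0\to Mz$, $au'_h\mapsto aw_h$, are $H$-equivariant. Tensor the second with $\id_{K(\ell^2H)}$, and the first with the projection onto the constant functions.

Conjugation by $\sum_hu_h'^*\ot e_{hh}$ carries $u'\ot\lambda$ to $1\ot\lambda_\mu$, where $\lambda_\mu$ is the projective regular representation. So the middle algebra is an elementary $H$-algebra. Inducing to $G$, we get homomorphisms
$$A\to D_0\ot\mathrm{Ind}_H^G(K(\ell^2H),\Ad\lambda_\mu)\to M\ot K(\ell^2G),$$
with the trivial action on $D_0$. Their composite is supported on $\ell^2(G/H)\subset\ell^2G$, where it equals
$$\Theta_j(a)=\sum_{gH}a\,\alpha_g(z)\ot e_{gH,gH}.$$
Consequently $\Theta=\bigoplus_j\Theta_j^{\oplus|H_j|}$ factors through an elementary $G$-algebra, because $\bigoplus_jD_j\ot F_j$ is a direct summand of $(\bigoplus D_j)\ot(\bigoplus F_j)$. It remains to compare $\Theta$ with $\iota^{\oplus|G|}$.

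\textit{Step 3: the outer part.} Let $S\subset A$ be a finite invariant set of contractions, and let $\epsilon>0$. Constants implied by $O(\epsilon)$ depend only on $G$ and the number of indices $j$. We again fix $j$.

The unital algebra $C^*(Az,(1\ot\Q)z,w_h)$ is a quotient of $(\tilde A_0\rtimes_\mu H)\ot\Q$, so Lemma \ref{lem:nd} applies to it. Inside $Mz$, each $L_n^i$ lies in the norm closure of an increasing union of finite dimensional algebras. Approximating $(e^i)^{1/2}$, we find finite dimensional unital subalgebras $L^0,L^1\subset Mz$ and positive contractions $f_i\in L^i$ with the following properties. First, $f_0^2+f_1^2=_\epsilon z$. Second, for each $c\in Sz\cup\{w_h\}$, both $f_ic$ and $cf_i$ are within $\epsilon$ of one element of $L^i$. Hence
\begin{equation}\label{eq:comm}
\|[uf_i,c]\|\le2\epsilon\quad\text{for every unitary }u\in(L^i)'\cap Mz.
\end{equation}

Put $M_1=(L^i)'\cap Mz$ and $M_2=z(M\rtimes G)z$. The canonical expectation followed by averaging over $U(L^i)$ satisfies the hypothesis of Theorem \ref{thm:quoted} (ii). We claim that $M_1'\cap M_2\cap Mu_g=0$ for $g\notin H$. An element $y$ of this set commutes with the centre of $L^i$. Let $(e_{ab})$ be the matrix units of a block of $L^i$. Then $e_{1a}ye_{b1}$ commutes with $e_{11}Me_{11}$, so it belongs to $(M'\cap(M\rtimes G))e_{11}$. Its coefficient at $g$ therefore lies in $Mz(g)z=0$. This proves the claim.

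Apply Theorem \ref{thm:quoted} (ii) to $f_iu_gf_i$, successively for all $g\notin H$. We get unitaries $x_k\in M_1$ and convex coefficients $t_k$ such that
$$\Big\|\sum_kt_k\,x_kf_i\,\alpha_g(x_kf_i)^*\Big\|\le\epsilon\qquad(g\notin H).$$
By \eqref{eq:comm}, $x_kf_i$ is within $2\epsilon$ of its average over $H$. Multiply these averages by $t_k^{1/2}$, and list the results for both values of $i$ as $(y_l)$. Then $y_l\in(Mz)^H$, the sums $\sum y_l^*y_l$ and $\sum y_ly_l^*$ are $z+O(\epsilon)$, and
$$\sum\|[y_l,a]\|^2=O(\epsilon^2)\quad(a\in S),\qquad\sum y_l\alpha_g(y_l)^*=O(\epsilon)\quad(g\notin H).$$

\textit{Step 4: conclusion.} The columns
$$v_{jl}=|G|^{-1/2}\sum_{gH_j}\alpha_g(y_l)\ot\delta_{gH_j}\in M\ot\ell^2(G/H_j)$$
are invariant. Up to $O(\epsilon)$ they satisfy
$$|H_j|\sum_lv_{jl}^*v_{jl}=\frac1{|G|}\sum_{g\in G}\alpha_g(z_j),\qquad|G|\sum_lv_{jl}v_{jl}^*=\sum_{gH_j}\alpha_g(z_j)\ot e_{gH_j,gH_j}.$$
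The first right-hand sides add up to $1$. The second is a projection acting as a unit on $\Theta_j(A)$. Also $\sum_l\|v_{jl}a-\Theta_j(a)v_{jl}\|^2=O(\epsilon^2)$ for $a\in S$. So the elements $v_{jl}\ot e_{ab}$, with $a\le|H_j|$ and $b\le|G|$, satisfy the hypothesis of Lemma \ref{lem:circ} for $\iota^{\oplus|G|}$ and $\Theta$.
\end{proof}

Put $CA=C_0(0,1]\ot A$. Let $h\in\Q$ be a positive contraction whose spectral measure is Lebesgue measure on $[0,1]$. It is unique up to approximate unitary equivalence. Define
$$\Lambda:C[0,1]\ot A\to A\ot\Q,\qquad\Lambda(f\ot a)=a\ot f(h).$$

\begin{lem}\label{lem:retr}
Let $M_0\subset M$ be a separable invariant C$^*$-subalgebra containing $A$. There is a homomorphism $r:CM_0\to(A\ot\Q)^\infty$ such that $r|_{CA}\doteq\Lambda|_{CA}$ in $(A\ot\Q\ot\N)^\infty$.
\end{lem}
\begin{proof}
Let $U$ be the universal $G$-algebra generated by $A$ and a sequence of contractions. Choose a surjection $\pi:U\to M_0$ that is the identity on $A$. Kaplansky's density theorem, applied to the generators, gives a net of homomorphisms $\pi_\nu:U\to A$ that fix $A$ and converge pointwise to $\pi$ in the strong$^*$ topology.

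Let $b$ be strictly positive in $\ker\pi$. Then $\pi_\nu(b)\to0$ weakly in $A$, so some rational convex combinations tend to $0$ in norm. Take the corresponding direct sums of the $\pi_\nu$. We obtain homomorphisms $\Pi_n:U\to A\ot M_{d(n)}\subset A\ot\Q$ with $\Pi_n(a)=a\ot1$ for $a\in A$ and $\|E\Pi_n(b)\|\to0$, where $E=\id\ot\mathrm{tr}$. It follows that $\|E\Pi_n(x)\|\to0$ for all $x\in\ker\pi$.

Let $(b_k)$ be an invariant approximate unit of $\ker\pi$ that is quasicentral in $U$. Put $e_n=\Pi_n(b_{k(n)})$, where $k(n)\to\infty$ so slowly that $\|E(e_n)\|\to0$. Write $e=(e_n)_n$ and $\Pi=(\Pi_n)_n$. Then $e$ commutes with $\Pi(U)$, and $(1-e)\Pi(\ker\pi)=0$. So
$$r(f\ot\pi(x))=f((1-e)\ot h)\,(\Pi(x)\ot1)$$
defines a homomorphism into $(A\ot\Q\ot\Q)^\infty\cong(A\ot\Q)^\infty$.

Let $\F$ be the central sequence algebra of the inclusion $A\to A\ot\Q\ot\N$, and regard $e$ as an element of $\F$. At the $n$-th coordinate put
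$$X_j=d(n)^{-1/2}\sum_{a,b}1\ot e_{ab}\ot c_{jab}=L_j+R_j^*.$$
These multipliers define elements of $\F$. We have $L_i^*L_j=R_i^*R_j=\delta_{ij}$ and $L_j^*e_nL_j=R_j^*e_nR_j=E(e_n)$. We draw two conclusions.

(a) We have $e^{1/2}X_i^*X_je^{1/2}=\delta_{ij}e$ in $\F$. So $\F$ contains arbitrarily many orthogonal elements equivalent to $e$, and every bounded quasitrace vanishes on the ideal generated by $e$.

(b) The column $Y=m^{-1/2}(X_1,\dots,X_m)^t$ satisfies $Y^*Y\ge(1-m^{-1/2})^2$ and $Y^*(e\ot1_m)Y\le1/m$. So $e$ is not invertible in any non-zero quotient of $\F$.

By (b), $(1-e)\ot h$ has spectrum $[0,1]$ in every non-zero quotient of $\F\ot\Q$. Hence $f((1-e)\ot h)$ and $f(1\ot h)$ are full for every non-zero $f\ge0$, and unbounded quasitraces are infinite on both. Bounded quasitraces agree on them by (a). Proposition \ref{pro:triv} shows that these two homomorphisms $C_0(0,1]\to\F\ot\Q$ are tracially equivalent. Multiplying by $A$ gives the conclusion.
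\end{proof}

\begin{thm}\label{thm:fact}
Let $A=A_0\ot\Q$ be a separable nuclear $G$-algebra. There are an elementary $G$-algebra $D$, a finite dimensional representation $V$ and homomorphisms
$$CA\xrightarrow{\ \sigma\ }D\xrightarrow{\ \eta\ }(A\ot\Q\ot K(V))^\infty$$
such that $\eta\sigma\doteq\Lambda|_{CA}$.
\end{thm}
\begin{proof}
Take $D',\sigma',\eta',V$ from Lemma \ref{lem:bidual}. Choose a separable $M_0$ so large that $\eta'$ maps into $M_0\ot K(V)$ and the tracial equivalence holds over $M_0\ot\N$. Take $r$ from Lemma \ref{lem:retr}, and put
$$D=CD',\qquad\sigma=\id\ot\sigma',\qquad\eta=\tfrac1{|G|}(r\ot\id_{K(V)})(\id\ot\eta').$$
Since $\N$ is exact, $(A\ot\Q)^\infty\ot\N$ maps naturally to $(A\ot\Q\ot\N)^\infty$. So the two lemmas give $\eta\sigma\doteq\Lambda|_{CA}$ over the latter algebra.

As $A\ot\Q$ is nuclear, Theorem \ref{thm:quoted} (i) gives a homomorphism $A\ot\Q\ot\N\to(A\ot\Q\ot\Q)^\infty$ with $x\ot1\mapsto x\ot1$. Apply it to each coordinate of the implementing contractions and pass to a diagonal sequence. This replaces $\N$ by $\Q$. Finally identify $\Q\ot\Q$ with $\Q$.
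\end{proof}

\section{$\W$-stable actions}\label{sec:W}

\begin{thm}\label{thm:uniq}
Let $A$ be a separable nuclear $G$-algebra, and let $P$ be any $G$-algebra. If $\phi,\psi:A\to P$ and $\phi\equiv\psi$, then $\phi\doteq\psi$. If moreover $A=A_0\ot\W$, and $P$ is $P_0\ot\Q$ or $(P_0\ot\Q)^\infty$, then $\phi\approx\psi$.
\end{thm}
\begin{proof}
For the first assertion we may tensor both maps with $\id_\Q$, so that Theorem \ref{thm:fact} applies. Let $\phi',\psi'$ be the maps induced on $(A\ot\Q\ot K(V))^\infty$. By Lemma \ref{lem:seq}, $\phi'\eta\equiv\psi'\eta$. Corollary \ref{cor:elem} gives $\phi'\eta\doteq\psi'\eta$, and composing with $\sigma$ gives $\phi'\Lambda\doteq\psi'\Lambda$ on $CA$.

For rational $s<1$, choose a projection $r\in\Q$ of trace $s$ and a positive contraction $f\in C_0(0,1]$ with $f(h)r=r$. If $v_n$ implement $1(\phi'\Lambda)\precsim t(\psi'\Lambda)$, then $f(h)v_nr$ implement $s\phi\precsim t\psi$. By symmetry, $\phi\doteq\psi$. For the second assertion, apply Lemma \ref{lem:W} and remove $\Q$.
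\end{proof}

\begin{thm}\label{thm:W}
Let $A=A_0\ot\W\ot\K_G$ and $B=B_0\ot\W\ot\K_G$, where $A_0$ and $B_0$ are separable nuclear $G$-algebras. Every isomorphism $\gamma:\T(B)\to\T(A)$ is induced by a conjugacy $\theta:A\to B$. Every homomorphism inducing $\gamma$ is approximately unitarily equivalent to $\theta$.
\end{thm}
\begin{proof}
The last sentence follows from Theorem \ref{thm:uniq}. By Theorem \ref{thm:O} (i), each $\gamma_F$ is induced by an isomorphism $\vartheta_F:A_F\to B_F$. For a homomorphism $j:F\to F'$, naturality of $\gamma$ and Lemma \ref{lem:seq} show that
\begin{equation}\label{eq:nat}
((\id\ot j)\vartheta_F)^\infty\text{ and }(\vartheta_{F'}(\id\ot j))^\infty\text{ agree on quasitraces.}
\end{equation}
Call $\psi:D\to B^\infty$ a \textit{copy} of $\phi:D\to A^\infty$ if $\psi_F$ and $\vartheta_F^\infty\phi_F$ agree on quasitraces for every $F$. For maps into $A^\infty\ot K(V)$ and $B^\infty\ot K(V)$, we use $\vartheta_{K(V)\ot F}$ instead. By $G$-stability, such maps are equivalent to maps into $A^\infty$ and $B^\infty$. By \eqref{eq:nat} for the corner embeddings, this passage preserves copies.

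\textit{Step 1: every $\eta:D\ot F\to A^\infty$ with elementary domain has a copy.} Put $\kappa=\eta^\flat$ and $\kappa'=\vartheta_{F^\circ}^\infty\kappa$. It is enough to show that $\kappa'^\sharp$ is a copy of $\kappa^\sharp$. We have $(D\ot F)_{F'}=D\ot(F\ot F')^G$. A quasitrace on this algebra is determined by its restrictions to the corners $D\ot q$, where $q$ runs over the minimal projections of $(F\ot F')^G$. Define
$$j_q:F^\circ\to K(V_F)\ot F',\qquad j_q(f)=(\mathrm{ev}\ot\id)(f\ot q).$$
Then $(\kappa^\sharp)_{F'}(d\ot q)=(\id\ot j_q)\kappa(d)$, and the same formula holds for $\kappa'$. Now apply \eqref{eq:nat} to $j_q$.

\textit{Step 2: the inclusion $A\to A^\infty$ has a copy.} Apply Theorem \ref{thm:fact} with $h$ and with $1-h$. Remove $\Q$ by a single homomorphism that sends $a\ot1$ to $a$, and so regard $\Lambda$ as a map into $A^\infty$. By Step 1, the restrictions of $\Lambda$ to $C_0(0,1]\ot A$ and $C_0[0,1)\ot A$ have copies $\psi^+$ and $\psi^-$. By Theorem \ref{thm:uniq} and a diagonal argument, these are unitarily equivalent on $C_0(0,1)\ot A$. So we may assume that they have the same restriction $\psi^0$. With $t$ the coordinate on $[0,1]$,
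$$\Psi(x)=\begin{pmatrix}\psi^+(tx)&\psi^0(\sqrt{t(1-t)}\,x)\\ \psi^0(\sqrt{t(1-t)}\,x)&\psi^-((1-t)x)\end{pmatrix}$$
is a homomorphism on $C[0,1]\ot A$. The unit vector $(\sqrt t,\sqrt{1-t})$ shows that its restrictions to the two cones are equivalent to $\psi^+$ and $\psi^-$. For positive $a\in A_F$, the element $1\ot a$ is the sum of the commuting elements $t\ot a$ and $(1-t)\ot a$. Hence $a\mapsto\Psi(1\ot a)$ gives a copy $\psi:A\to B^\infty$ of the inclusion.

\textit{Step 3: intertwining.} We use the argument of \cite[Theorem 4.3]{G1}. Lift $\psi$ to a sequence of maps $\psi_n:A\to B$. Every subsequence defines another copy of the inclusion, so any two subsequences are unitarily equivalent by Theorem \ref{thm:uniq}. Thus, given a finite set and a tolerance, any two $\psi_n$ with large indices are conjugate by an invariant unitary within that tolerance. After passing to a subsequence and conjugating, $(\psi_n)$ converges pointwise to a homomorphism $\phi:A\to B$. It is again a copy of the inclusion. Cuntz comparison in $(B_F)^\infty$ restricts to Cuntz comparison in $B_F$, so \eqref{eq:rob} gives $\T(\phi)=\gamma$.

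In the same way we realize $\gamma^{-1}$. Both composites are approximately unitarily equivalent to the identity by Theorem \ref{thm:uniq}. Elliott's intertwining argument, with invariant unitaries, gives $\theta$.
\end{proof}

The traces on an $\OO_2$-stable algebra are exactly the $\tau_I$, and $\OO_2\ot\W\ot\K\cong\OO_2\ot\K$. So we obtain the following equivariant form of Kirchberg's theorem.

\begin{cor}
Let $A$ and $B$ be separable nuclear $G$-algebras. The actions on $A\ot\OO_2\ot\K$ and $B\ot\OO_2\ot\K$ are cocycle conjugate if and only if the ideal lattices of $(A\ot F)\rtimes G$ and $(B\ot F)\rtimes G$ are isomorphic, naturally in the finite dimensional $G$-algebra $F$.
\end{cor}

\section{Equivariant $KK$-theory with ideals}\label{sec:KK}
In this section $A$ is a separable nuclear $G$-algebra, and $P$ is a $\sigma$-unital $G$-stable $G$-algebra.

\begin{Def}
An \textit{ideal system} $\Gamma$ from $A$ to $P$ assigns an ideal $\Gamma(I)$ of $P_F$ to every $F$ and every ideal $I$ of $A_F$. A homomorphism $\phi$ \textit{generates} $\Gamma$ if $\phi_F(I)$ always generates $\Gamma(I)$ as an ideal. An equivariant $A$-$P$ correspondence $\E$ is \textit{admissible} if $\langle\xi,x\xi\rangle\in\Gamma(I)$ for all $F$, $I$, $x\in I$ and $\xi\in\E_F=(\E\ot F)^G$. The group $KK^G(\Gamma;A,P)$ consists of the admissible equivariant Kasparov modules, modulo homotopies that are admissible for the system $I\mapsto C([0,1],\Gamma(I))$.
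\end{Def}

Zero representations are admissible. Admissibility passes to countable direct sums, invariant submodules and external tensor products with modules carrying the trivial action. By $G$-stability, $(\E\ot_P\E')_F=\E_F\ot_{P_F}\E'_F$. So an internal tensor product of admissible modules is admissible for the composed system.

The Kasparov product and the standard simplifications of Kasparov modules use only these operations on the underlying modules. Therefore, as for Kirchberg's groups \cite[Section 12]{G2}, we have products for composed systems, and classes and homotopies are represented by Cuntz pairs of admissible equivariant representations. The \textit{identity system} is $I\mapsto I$, and invertibility of a class refers to it. If $R$ is simple and nuclear with the trivial action, we identify the ideals of $A_F\ot R$ with those of $A_F$.

Call a homomorphism on $A$ \textit{null} if it is the restriction to $A\ot1$ of a homomorphism on $A\ot\OO_2$.

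\begin{lem}\label{lem:null}
Let $\omega_1,\omega_2$ be null homomorphisms from $A$ to any $G$-algebra. If they generate the same ideal system, then $\omega_1\approx_{\rm as}\omega_2$.
\end{lem}
\begin{proof}
For positive $x\in A_F$, the two images of $x$ are properly infinite or zero, and they generate the same ideal. So $\omega_1\equiv\omega_2$, and $\omega_1\doteq\omega_2$ by Theorem \ref{thm:uniq}. Approximate $\Q$ by matrix algebras and use $\omega_i^{\oplus k}\approx\omega_i$. This gives $\omega_1\precsim\omega_2$, say by contractions $v_n$.

Rotating from $v_n$ in one copy of $\omega_2$ to $v_{n+1}$ in another, we get a continuous path that implements $\omega_1\precsim\omega_2\oplus\omega_2$. The same holds with the roles exchanged. Now form $\F(\omega_1\oplus\omega_2)$ with bounded continuous paths in place of sequences. There $p$ and $q$ are full, and their corners contain $\OO_2$ unitally. So they are properly infinite with $K_0$-class zero, and hence equivalent \cite{Cu}.
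\end{proof}

\begin{lem}\label{lem:mult}
Let $D$ be a C$^*$-algebra, and let $y=\sum y_n$ be a strictly convergent sum of positive elements of $D$. Let $b_n\in D_+$ be orthogonal, with $[y_n]\le[b_n]$. Suppose that their support projections $p_n\in D^{**}$ satisfy $\|x\sum_{n>N}p_n\|\to0$ for $x\in D$. If $b\in M(D)_+$ and $bb_n=b_n$ for all $n$, then $[y]\le[b]$ in the Cuntz semigroup of $M(D)$.
\end{lem}
\begin{proof}
Given $\delta>0$, choose $z_n\in\overline{b_nD}$ with $z_n^*z_n=(y_n-2^{-n}\delta)_+$. The ranges are orthogonal, so the partial sums of $z=\sum z_n$ are bounded. The hypotheses on $y_n$ and $p_n$ give strict convergence. Then $z^*bz=z^*z=_\delta y$.
\end{proof}

\begin{pro}\label{pro:KK}
Put $A'=A\ot\OO_\infty$, and let $\Gamma$ be an ideal system generated by some homomorphism $A'\to P$.\\
(i) Every element of $KK^G(\Gamma;A',P)$ is the class of a homomorphism generating $\Gamma$.\\
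(ii) If $\phi,\psi:A'\to P$ generate $\Gamma$ and have the same class, then $\phi|_A\approx_{\rm as}\psi|_A$.
\end{pro}
\begin{proof}
Using an embedding $\OO_\infty\ot\OO_2\to\OO_\infty$, we find a null homomorphism $\omega$ on $A'$ that generates $\Gamma$. By the equivariant stabilization theorem \cite{MP}, $\overline{\omega(A')P}\oplus P\cong P$. So we may assume that $\omega$ contains the zero representation on $P$ as a summand, and commutes with isometries $s_1,s_2,\dots\in M(P)^G$ with orthogonal ranges. Let $\Omega:A'\to M(P\ot\K)$ be the infinite repeat of $\omega$.

\textit{Absorption.} Let $\kappa$ be an admissible representation, and let $\bar\kappa$ be its infinite repeat. For positive $x\in A'_F$ and $\epsilon>0$, write $\bar\kappa_F((x-\epsilon)_+)$ as a strict sum of positive compact elements $y_n$. They lie in the ideal generated by $c=\omega_F((x-\epsilon)_+)$. Apply Lemma \ref{lem:mult} with $b_n=c\ot k_n$, where the $k_n\in\K_+$ are orthogonal and of infinite rank. This gives $[\bar\kappa_F((x-\epsilon)_+)]\le[\Omega_F(x)]$. So $\bar\kappa\oplus\Omega$ and $\Omega$ generate the same system in the multiplier algebra, and $\bar\kappa\precsim\Omega$ by Lemma \ref{lem:null}.

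Now we follow the proof of the Voiculescu-Kasparov theorem. Using the zero summand and disjoint copies of $\Omega$, we get invariant isometries $V_n$ with orthogonal ranges that intertwine $\bar\kappa$ and $\Omega$, with summable errors on a dense set. For a quasicentral partition of unity, $\sum V_nf_n$ is an isometry that intertwines them modulo compacts. Since $\bar\kappa\cong\kappa\oplus\bar\kappa$, the representation $\kappa\oplus\Omega$ is unitarily equivalent to a compact perturbation of $\Omega$.

(i) By absorption, a class is represented by a pair $(\kappa^+,\kappa^-)$ of compact perturbations of $\Omega$. Let $s=(s_1,s_2,\dots)$. Then $x\mapsto sxs^*$ is a homomorphism $P\ot\K\to P$, and $\omega(a)sxs^*=s\Omega(a)xs^*$. Hence
$$\phi^\pm=\omega+s(\kappa^\pm-\Omega)s^*$$
are admissible homomorphisms $A'\to P$. They act as $\kappa^\pm$ on the submodule $s\ell^2(P)\subset P$, and their difference is compact on this submodule. So the module $\{\xi\in C([0,1],P)\mid\xi(0)\in s\ell^2(P)\}$ gives a homotopy from $(\kappa^+,\kappa^-)$ to $(\phi^+,\phi^-)$. Let $\nu$ be $\id_A$ tensored with an endomorphism of $\OO_\infty$ of $KK$-class $-1$. Since $[\omega]=0$, the homomorphism $\phi^+\oplus\phi^-\nu\oplus\omega$ is as required.

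(ii) Apply this construction over $C([0,1],P)$ to a homotopy from $(\phi,0)$ to $(\psi,0)$. We get a homotopy $\chi_t=\phi_t^+\oplus\phi_t^-\nu\oplus\omega$ that generates the system $C([0,1],\Gamma)$. At $t=0$, $\kappa^+_0$ is the orthogonal sum of $\kappa_0^-$ and a copy of $\phi$, so $\phi_0^+\approx_{\rm as}\phi\oplus\phi_0^-$.

From now on we restrict all maps to $A$. For any $\chi$ on $A'$, the map $\chi\oplus\chi\nu$ is null on $A$, because it comes from a projection of class zero in $M_2(\OO_\infty)$. Also $1\in\OO_\infty$ is equivalent to its sum with such a projection. By Lemma \ref{lem:null}, if $\chi$ generates $\Gamma$, then
\begin{equation}\label{eq:abs}
\chi\oplus\chi\nu\approx_{\rm as}\omega,\qquad\chi\oplus\omega\approx_{\rm as}\chi\qquad\text{on }A.
\end{equation}
In the same way $\chi_0\approx_{\rm as}\phi$ and $\chi_1\approx_{\rm as}\psi$ on $A$.

For a fine partition $0=t_0<\dots<t_N=1$, the maps
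$$\chi_0\oplus\bigoplus_{i=1}^N(\chi_{t_i}\nu\oplus\chi_{t_i})\qquad\text{and}\qquad\bigoplus_{i=0}^{N-1}(\chi_{t_i}\oplus\chi_{t_i}\nu)\oplus\chi_1$$
are close on a given finite set. By \eqref{eq:abs}, $\chi_0\approx\chi_1$ on $A$. Apply this argument in $C([0,1],P)$ to the homotopy $s\mapsto(\chi_{st})_t$. We get norm continuous paths of invariant unitaries $u_n(t)$ with $\Ad(u_n(t))\chi_0\to\chi_t$ on $A$, uniformly in $t$. Replacing $u_n(t)$ by $u_n(t)u_n(0)^*$, we may assume $u_n(0)=1$. The paths $t\mapsto u_n(1)u_n(t)^*u_{n+1}(t)$ join up to show $\chi_0\approx_{\rm as}\chi_1$ on $A$.
\end{proof}

An isomorphism $\gamma:\T(B)\to\T(A)$ defines an ideal system from $A$ to $B$ by $\gamma_F(\tau_{\gamma(I)})=\tau_I$. If $\gamma=\T(\phi)$, then $\phi$ generates this system.

\begin{cor}\label{cor:Oinf}
Let $A$ and $B$ be separable, nuclear and $G$-stable, and let $\gamma:\T(B)\to\T(A)$ be an isomorphism. For every $\kappa\in KK^G(\gamma;A,B)$ there is a homomorphism $k:A\ot\OO_\infty\to B\ot\OO_\infty$ that generates $\gamma$ and has class $\kappa\ot\id$. If $\kappa$ is invertible, every such $k$ is approximately unitarily equivalent to a conjugacy.
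\end{cor}
\begin{proof}
Theorem \ref{thm:W} gives a conjugacy $A\ot\W\ot\OO_2\to B\ot\W\ot\OO_2$ that generates $\gamma$. The algebras $\W\ot\OO_2\cong\OO_2\ot\K$ and $\OO_\infty$ embed in each other. So Proposition \ref{pro:KK} applies, and part (i) gives $k$. Let $l$ realize $\kappa^{-1}$ in the same way. Apply part (ii) to $lk\ot\id_{\OO_\infty}$ and the identity, and remove $\OO_\infty$. We get $lk\approx\id$, and similarly $kl\approx\id$. Elliott's intertwining argument completes the proof.
\end{proof}

\section{$\Z$-stable actions}\label{sec:Z}

\subsection{Rigidity}
Choose a unital copy of $\OO_\infty$ in $M(\W)/\W$, and let $\mathcal T\subset M(\W)$ be its preimage:
$$0\to\W\to\mathcal T\to\OO_\infty\to0.$$
Then $\mathcal T$ is separable and nuclear, and $\mathbb C\to\mathcal T$ is a $KK$-equivalence. The trace of $\W$ extends to a faithful tracial state $\bar\tau$ on $\mathcal T$. By Theorem \ref{thm:quoted} (iii), there is a unital trace preserving embedding
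$$j:\mathcal T\to\Z.$$
This embedding allows us to combine the results for $\W$ and for $\OO_\infty$.

\begin{lem}\label{lem:path}
There is a constant $c$ with the following property. Let $A\subset B$ be a nondegenerate inclusion of separable $G$-algebras, of the form $A_0\ot\Z\subset B_0\ot\Z$, that is approximately unitarily equivalent to a conjugacy. For finite sets $S\subset A$ and $S'\subset B$ and $\epsilon>0$, there is a $c$-Lipschitz path of unitaries $z(t)\in M(B)^G$, $t\in[0,1]$, with $z(0)=1$ and
$$\|[z(t),a]\|<\epsilon\quad(a\in S),\qquad\mathrm{dist}(z(1)^*bz(1),A)<\epsilon\quad(b\in S').$$
\end{lem}
\begin{proof}
Let $\Phi$ be a conjugacy such that $\Ad(u_n)\Phi$ converges to the inclusion. Put $y_n=\Phi^{-1}(u_n)\in M(A)\subset M(B)$. We have $\Ad(u_m)(b)\to\Phi^{-1}(b)$ for $b\in B$, and $\Ad(y_n)(a)\to\Phi^{-1}(a)$ for $a\in A$. So for large $m$ and $n$, the unitary $x=u_m^*y_n$ almost commutes with $S$, and each $x^*bx$ with $b\in S'$ is close to some $a_b\in A$.

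Choose $y$ in the same way for $S\cup\{a_b\}$ and $S'$, and put $w=xy^*x^*y$. Then $w^*bw$ is close to $y^*by$, and so it is close to $A$. By Theorem \ref{thm:quoted} (iv), the commutator of two universal unitaries is joined to $1$ by a fixed Lipschitz path in $C^*(\mathbb F_2)\ot\Z$. The image of this path in $M(B)^G\ot\Z$ almost commutes with $S\ot1$, provided $x$ and $y$ were chosen accurately enough. Finally remove $\Z$.
\end{proof}

\begin{thm}\label{thm:rigid}
Let $\phi:A\to B$ be a homomorphism of separable nuclear $G$-stable $G$-algebras. Suppose that $\gamma=\T(\phi)$ is an isomorphism and that $[\phi]\in KK^G(\gamma;A,B)$ is invertible. Then $\phi\ot\id_\Z$ is approximately unitarily equivalent to a conjugacy.
\end{thm}
\begin{proof}
The map $\phi$ is injective. The module $\overline{\phi(A)B}$ is full and absorbs $\ell^2(G\times\mathbb N)$, so it is equivariantly isomorphic to $B$ \cite{MP}. We may therefore assume that $\phi$ is a nondegenerate inclusion. Replace it by $\phi\ot\id_\Z$. By Theorem \ref{thm:W} and Corollary \ref{cor:Oinf}, Lemma \ref{lem:path} applies to both $\phi\ot\id_\W$ and $\phi\ot\id_{\OO_\infty}$. Fix finite sets $S\subset A\ot1$ and $S'\subset B\ot1$ in $B\ot\mathcal T$, and $\epsilon>0$.

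\textit{Step 1: the quotient.} Take a path from Lemma \ref{lem:path} for the images of $S$ and $S'$ in $B\ot\OO_\infty$. Lift it to a path of unitaries $z(t)\in M(B\ot\mathcal T)^G$ with $z(0)=1$. Let $D$ be the separable algebra generated by this path and $B\ot\mathcal T$. Let $e=(e_n)_n$ be an invariant approximate unit of $B\ot\W$ that is quasicentral for $D$. The homomorphism
$$C([0,1],D)\to M(B\ot\mathcal T)^\infty,\qquad f\ot d\mapsto f(e)d,$$
vanishes on $C_0([0,1),B\ot\W)$. Let $x$ be the image of $t\mapsto z(1-t)$.

For $a\in S$, the function $t\mapsto[z(1-t),a]$ vanishes at $1$ and has norm less than $\epsilon$ modulo $B\ot\W$. So $\|[x,a]\|<\epsilon$. Also $x$ and $z(1)$ have the same image over $B\ot\OO_\infty$. Passing to a late coordinate, we get a unitary $x\in M(B\ot\mathcal T)^G$ with
$$\|[x,a]\|<\epsilon\quad(a\in S),\qquad x^*bx=_\epsilon a_b+c_b\quad(b\in S'),$$
where $a_b\in A\ot\mathcal T$ and $c_b\in B\ot\W$.

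\textit{Step 2: the ideal.} Now let $e=(e_n)_n$ be an invariant approximate unit of $A\ot\W$ that is quasicentral for $A\ot\mathcal T$. It is also an approximate unit of $B\ot\W$. Apply Lemma \ref{lem:path} to $\phi\ot\id_\W$ at each coordinate. We get a continuous path of invariant unitaries $z(t)\in M(B\ot\W)^\infty$ with $z(0)=1$. It commutes with $e$ and with $e(A\ot\mathcal T)$, and $z(1)^*c_bz(1)\in(A\ot\W)^\infty$.

Let $y$ be the image of this path under $f\ot z(t)\mapsto f(e)z(t)$. Then $y-1$ is a limit of sums of elements $f(e)z(t)$ with $f\in C_0(0,1]$. These lie in $(B\ot\W)^\infty$ and commute with $A\ot\mathcal T$. Since $e$ acts as a unit on $c_b$, we have $y^*c_by=z(1)^*c_bz(1)$. Lift $y$ to invariant unitaries $y_n\in1+B\ot\W$. For large $n$, the unitary $u=xy_n$ satisfies
$$\|[u,a]\|<2\epsilon\quad(a\in S),\qquad\mathrm{dist}(u^*bu,A\ot\mathcal T)<2\epsilon\quad(b\in S').$$

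\textit{Step 3.} Apply $\id\ot j$ to $u$, and then remove $\Z$. We obtain invariant unitaries in $M(B)$ that almost commute with a given finite subset of $A$ and conjugate a given finite subset of $B$ almost into $A$. The one-sided intertwining argument \cite[Proposition 2.3.5]{Ro1} gives the conclusion.
\end{proof}

\subsection{The pairing}
For a separable $G$-algebra $A$, put
$$\C(A)=M(A\ot\W)/(A\ot\W),\qquad\rho_A:A\to\C(A),\quad a\mapsto a\ot1.$$
Through $A\ot\mathcal T\subset M(A\ot\W)$, the map $\rho_A$ extends to $A\ot\OO_\infty$. If $A$ is unital, simple, nuclear and monotracial, then $A\ot\W\cong\W$, and $K_0(\rho_A):K_0(A)\to\mathbb R$ is the usual pairing with the trace. In general we use the $KK$-class of $\rho_A$ as the pairing. A conjugacy $\theta:A\ot\W\to B\ot\W$ extends to the multiplier and corona algebras, and we denote both extensions by $\bar\theta$.

\begin{lem}\label{lem:pair}
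Let $A$ and $B$ be separable, nuclear and $G$-stable, and let $\theta:A\ot\W\to B\ot\W$ be a conjugacy inducing $\gamma:\T(B)\to\T(A)$.\\
(i) The map $\bar\theta\rho_A$ generates the system $\bar\gamma$, where $\bar\gamma(I)$ is the ideal generated by $(\rho_B)_F(\gamma(I))$.\\
(ii) Up to unitary equivalence in $\C(B)$, the map $\bar\theta\rho_A:A\to\C(B)$ depends only on $\gamma$.
\end{lem}
\begin{proof}
(i) We have $\C(B)_F=\C(B_F)$, and we omit the index $F$. Let $a=(a_0-\epsilon)_+$ with $a_0\in I_+$. By symmetry, it is enough to show that $\bar\theta\rho_A(a)\in\bar\gamma(I)$.

Take $w\in\W_+$ of norm one. The class of $\theta(a\ot(w-\frac12)_+)$ is compactly contained in a class from $\gamma(I)\ot\W$. So it is dominated by a finite multiple of $[b\ot w]$, for some $b,b'\in\gamma(I)_+$ with $b'b=b$. Hence there is a constant $K$ with $d_{\gamma\tau}(a)\le Kd_\tau(b)$ for all $\tau\in T(B)$.

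Choose non-zero orthogonal $g_n\in\W_+$ such that each member of some approximate unit of $\W$ is orthogonal to all but finitely many of them. Since $\tau_\W$ is bounded, $\W$ has a partition of unity with $Kd_{\tau_\W}(f_n)\le d_{\tau_\W}(g_n)$ for $n\ge2$. Traces determine Cuntz comparison in $B\ot\W$, so $[\theta(a\ot f_n^2)]\le[b\ot g_n]$ for $n\ge2$. Lemma \ref{lem:mult} gives $[\bar\theta(a\ot(1-f_1^2))]\le[b'\ot1]$, as required.

(ii) Put $D=A\ot\W$. By Theorem \ref{thm:W}, it is enough to treat an automorphism $\theta=\lim\Ad(u_n)$ of $D$ with invariant unitaries $u_n$.

We first claim that every unitary $u\in\F(\id_D)$ is a product of two exponentials with exponents of norm at most $2\pi$. Let $H=e^{2\pi ih}\in\Q$, and let $\zeta$ be the generator of $C(\mathbb T)$. The homomorphisms $C(\mathbb T)\to C(\mathbb T)\ot\Q$ given by $\zeta\ot H$ and $1\ot H$ are full and agree on bounded traces. So they are tracially equivalent. Substitute $u$ for $\zeta$, multiply by $D$, and apply Lemma \ref{lem:W} to the resulting maps on $C(\mathbb T)\ot D$. We find that $u\ot H$ and $1\ot H$ are conjugate in $\F(\id_D\ot1_\Q)$. Write $u\ot1=(u\ot H)(1\ot H)^*$ and remove $\Q$. This proves the claim.

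Hence, for a finite set $S\subset D$ and $\epsilon>0$, every sufficiently central invariant unitary $u$ admits a $4\pi$-Lipschitz path of invariant unitaries $y(t)$ with $y(0)=1$ such that $y(t)x=_\epsilon xy(t)$ and $y(1)x=_\epsilon ux$ for $x\in S$.

Fix a partition of unity $(f_k)$ in $D$ with $\sum_k\|[f_k,a_l]\|<\infty$ for a dense sequence $(a_l)$ in $A\ot1$. Divide $\mathbb N$ into consecutive intervals $J_n$ of length $n$. Let $S_n$ consist of the $f_k$ and $a_lf_k$ with $k\le\max J_{n+1}$ and $l\le n$. After passing to a subsequence, $\Ad(u_n)$ is within $2^{-n}$ of $\theta$ on $S_n$, and $u_n^*u_{n+1}$ admits a path $y_n$ for $(S_n,2^{-n})$. If $k$ is the $i$-th element of $J_n$, put $w_k=u_ny_n(i/n)$.

For $|m-k|\le1$, the maps $\Ad(w_k)$ agree with $\theta$ on $f_m$ and $a_lf_m$ up to errors summable in $k$, and $\|(w_{k+1}-w_k)f_m\|\to0$. So the strictly convergent sum $v=\sum_k\theta(f_k)w_kf_k$ is unitary modulo $D$, and $va_l-\bar\theta(a_l)v\in D$ for all $l$.
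\end{proof}

By Theorem \ref{thm:W} and Lemma \ref{lem:pair}, the following condition depends only on $\gamma$ and $\kappa$.

\begin{Def}
Let $A$ and $B$ be separable, nuclear and $G$-stable. An isomorphism $\gamma:\T(B)\to\T(A)$ and a class $\kappa\in KK^G(\gamma;A,B)$ are \textit{compatible} if
$$[\rho_B]\circ\kappa=[\bar\theta\rho_A]\quad\text{in }KK^G(\bar\gamma;A,\C(B)\ot\K_G),$$
where $\theta:A\ot\W\to B\ot\W$ is a conjugacy inducing $\gamma$.
\end{Def}

\subsection{Classification}

\begin{thm}\label{thm:main}
Let $\alpha$ and $\beta$ be actions of a finite group $G$ on separable nuclear C$^*$-algebras $A_0$ and $B_0$. Put $A=A_0\ot\K_G$ and $B=B_0\ot\K_G$. The following are equivalent.\\
(i) The actions $\alpha\ot\id$ on $A_0\ot\Z\ot\K$ and $\beta\ot\id$ on $B_0\ot\Z\ot\K$ are cocycle conjugate.\\
(ii) There are an isomorphism $\gamma:\T(B)\to\T(A)$ and an invertible class $\kappa\in KK^G(\gamma;A,B)$ that are compatible.

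Moreover, every pair as in (ii) is induced by a homomorphism $A\ot\Z\to B\ot\Z$ that is approximately unitarily equivalent to a conjugacy.
\end{thm}
\begin{proof}
The embedding $A\to A\ot\Z$ identifies the invariants and commutes with $\rho$. Its tensor product with $\id_\W$ is approximately unitarily equivalent to a conjugacy. The proof of Lemma \ref{lem:pair} (ii) applies equally to nondegenerate endomorphisms $\lim\Ad(u_n)$. So this embedding gives a compatible pair, and (i) implies (ii).

Assume (ii). Take $\theta$ from Theorem \ref{thm:W} and $k$ from Corollary \ref{cor:Oinf}. The maps $\bar\theta\rho_A$ and $\rho_Bk$ from $A\ot\OO_\infty$ to $\C(B)$ both generate $\bar\gamma$. They have the same class, by compatibility and because $\mathbb C\to\OO_\infty$ is a $KK$-equivalence. By Proposition \ref{pro:KK} (ii), $\bar\theta\rho_A\approx_{\rm as}\rho_Bk$ on $A$.

In a corona algebra, such an equivalence is implemented by a single contraction (compare \cite{PW}). Indeed, lift the path to invariant contractions $v_t\in M(B\ot\W)$, and choose $t_n\to\infty$ with $\|v_{t_{n+1}}-v_{t_n}\|\to0$. Choose a partition of unity that is quasicentral for lifts of the two ranges, such that $f_n$ almost commutes with $v_{t_m}$ for $m\le n+1$. Take $f_n$ so far out that, multiplied by $f_n$, the errors of $v_{t_n}$ on the first $n$ elements of a dense sequence have almost their quotient norms. Then $v=\sum f_nv_{t_n}f_n$ implements the equivalence modulo $B\ot\W$.

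Let $U$ be the unitary \eqref{eq:dil} built from $v$, and put
$$\Theta(a)=U(\bar\theta(a\ot1)\oplus0)U^*\qquad(a\in A).$$
Its image in $M_2(\C(B))$ is $\rho_Bk(a)\oplus0$. So $\Theta$ is a homomorphism $A\to M_2(B\ot\mathcal T)$ that lifts $k|_A\oplus0$. Define
$$\phi=(\id\ot j)\Theta:A\to M_2(B\ot\Z)\cong B\ot\Z.$$

We compute $\T(\phi)$. For $\tau\in T(B_F)$, the trace $\tau\ot\tau_\Z$ pulls back to $\tau\circ(\id\ot\bar\tau)$ on $B_F\ot\mathcal T$. Let $(e_n)$ be an approximate unit of $B_F\ot\W$. Then $(\id\ot\bar\tau)(e_nye_n)\to(\id\ot\bar\tau)(y)$ in norm for $y\in B_F\ot\mathcal T$. By lower semicontinuity, the pulled back trace is the restriction of the canonical extension of $\tau\ot\tau_\W$ to $M(B_F\ot\W)$. That extension is invariant under $U$, and $\bar\theta$ pulls it back to the canonical extension of $\gamma_F(\tau)\ot\tau_\W$. Hence $\T(\phi)=\gamma$.

Next we compute $[\phi]$. For an ideal $I$ of $A_F$, the elements of $\Theta_F(I)$ multiply $M_2(B_F\ot\W)$ into $M_2(\gamma(I)\ot\W)$. As $\W$ is essential in $\mathcal T$, they lie in $M_2(\gamma(I)\ot\mathcal T)$. So $\Theta$ is admissible for the system $I\mapsto\gamma(I)\ot\mathcal T$. The unital maps from $\mathbb C$ to $\mathcal T$, $\OO_\infty$ and $\Z$ are $KK$-equivalences, and they commute with $j$ and the quotient map. Since $\Theta$ lifts $k|_A\oplus0$, it follows that $[\phi]=\kappa\ot[1_\Z]$.

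By Theorem \ref{thm:rigid}, $\phi\ot\id_\Z$ is approximately unitarily equivalent to a conjugacy. Identifying $\Z\ot\Z$ with $\Z$ completes the proof.
\end{proof}

To pass from cocycle conjugacy to conjugacy, we keep track of the averaging projection, as in \cite{I} and \cite{N1}. For unital $A_0$, let $e_\alpha\in A^G\cong(A_0\rtimes G)\ot\K$ be this projection, and let $I_\alpha$ be the ideal it generates. By admissibility, $\kappa$ induces a map $\kappa_*:K_0(I)\to K_0(\gamma(I))$ for each ideal $I$ of $A^G$.

\begin{cor}\label{cor:unital}
Suppose that $A_0$ and $B_0$ are unital. Then $\alpha\ot\id_\Z$ and $\beta\ot\id_\Z$ are conjugate if and only if there is a pair $(\gamma,\kappa)$ as in Theorem \ref{thm:main} (ii) with $\gamma(I_\alpha)=I_\beta$ and $\kappa_*[e_\alpha]=[e_\beta]$ in $K_0(I_\beta)$.
\end{cor}
\begin{proof}
Necessity is clear. Conversely, let $\Phi:A\ot\Z\to B\ot\Z$ be the conjugacy from Theorem \ref{thm:main}. The projections $\Phi(e_\alpha\ot1)$ and $e_\beta\ot1$ are full in $I_\beta\ot\Z$ and have the same $K_0$-class there. By Theorem \ref{thm:quoted} (iv), they are equivalent through an invariant partial isometry. So the corners $A_0\ot\Z$ and $B_0\ot\Z$ are conjugate.
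\end{proof}

Finally, let $\Z_0$ be the algebra in Robert's class with $K_0=\mathbb Z$, $K_1=0$, a unique tracial state, no unbounded traces and zero pairing. It is used in \cite[Section 5]{N1} to construct a symmetry of $\W$. For $\Z_0$-stable actions the compatibility condition disappears.

\begin{cor}
The actions $\alpha\ot\id$ on $A_0\ot\Z_0\ot\K$ and $\beta\ot\id$ on $B_0\ot\Z_0\ot\K$ are cocycle conjugate if and only if $KK^G(\gamma;A,B)$ contains an invertible element for some isomorphism $\gamma:\T(B)\to\T(A)$.
\end{cor}
\begin{proof}
The algebra $\Z_0$ is $\Z$-stable and $KK$-equivalent to $\mathbb C$, and $\Z_0\ot\W\cong\W$. So tensoring with it changes neither $\T$ nor the $KK$-groups. The map $\rho_{A\ot\Z_0}$ factors as
$$A\ot\Z_0\xrightarrow{\ \id\ot\rho_{\Z_0}\ }A\ot\C(\Z_0)\longrightarrow\C(A\ot\Z_0).$$
Both maps respect the ideal systems, because $\C(\Z_0)\cong M(\W)/\W$ is simple. The class of $\rho_{\Z_0}$ in $KK(\Z_0,\C(\Z_0))\cong\mathbb R$ is the trace of a generator of $K_0(\Z_0)$, which is zero. Hence $[\rho_{A\ot\Z_0}]=0$, and similarly for $B$. Every pair is therefore compatible, and Theorem \ref{thm:main} applies.
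\end{proof}

\begin{thebibliography}{99}
\bibitem{BBSTWW} J. Bosa, N. Brown, Y. Sato, A. Tikuisis, S. White and W. Winter, \textit{Covering dimension of C$^*$-algebras and 2-coloured classification}, Mem. Amer. Math. Soc. 257 (2019).
\bibitem{CGSTW} J. Carri\'on, J. Gabe, C. Schafhauser, A. Tikuisis and S. White, \textit{Classifying $^*$-homomorphisms I: Unital simple nuclear C$^*$-algebras}, arXiv:2307.06480.
\bibitem{CDS} J. Castillejos, B. Debets and G. Szab\'o, \textit{A homotopy rigidity theorem for $\Z_0$-stable C$^*$-algebras}, arXiv:2505.04857.
\bibitem{CHJ} Q. Chen, R. Hern\'andez Palomares and C. Jones, \textit{K-theoretic classification of inductive limit actions of fusion categories on AF-algebras}, Comm. Math. Phys. 405 (2024).
\bibitem{Cu} J. Cuntz, \textit{K-theory for certain C$^*$-algebras}, Ann. of Math. 113 (1981).
\bibitem{ERS} G. Elliott, L. Robert and L. Santiago, \textit{The cone of lower semicontinuous traces on a C$^*$-algebra}, Amer. J. Math. 133 (2011).
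\bibitem{G1} J. Gabe, \textit{A new proof of Kirchberg's $\OO_2$-stable classification}, J. Reine Angew. Math. 761 (2020).
\bibitem{G2} J. Gabe, \textit{Classification of $\OO_\infty$-stable C$^*$-algebras}, Mem. Amer. Math. Soc. 293 (2024).
\bibitem{GS} J. Gabe and G. Szab\'o, \textit{The dynamical Kirchberg-Phillips theorem}, Acta Math. 232 (2024).
\bibitem{Gar} E. Gardella, \textit{A classification theorem for amenable, strongly outer actions}, arXiv:2612.11494.
\bibitem{HT1} U. Haagerup and S. Thorbj{\o}rnsen, \textit{Random matrices and K-theory for exact C$^*$-algebras}, Doc. Math. 4 (1999).
\bibitem{HT2} U. Haagerup and S. Thorbj{\o}rnsen, \textit{A new application of random matrices: $\mathrm{Ext}(C^*_{\rm red}(F_2))$ is not a group}, Ann. of Math. 162 (2005).
\bibitem{I} M. Izumi, \textit{Finite group actions on C$^*$-algebras with the Rohlin property, I}, Duke Math. J. 122 (2004).
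\bibitem{J} B. Jacelon, \textit{A simple, monotracial, stably projectionless C$^*$-algebra}, J. Lond. Math. Soc. 87 (2013).
\bibitem{Ji} X. Jiang, \textit{Nonstable K-theory for $\Z$-stable C$^*$-algebras}, arXiv:math/9707228.
\bibitem{Jo} V. Jones, \textit{Actions of finite groups on the hyperfinite type II$_1$ factor}, Mem. Amer. Math. Soc. 28 (1980).
\bibitem{KK} A. Kishimoto and A. Kumjian, \textit{Simple stably projectionless C$^*$-algebras arising as crossed products}, Canad. J. Math. 48 (1996).
\bibitem{LN} H. Lin and P. W. Ng, \textit{Extensions of C$^*$-algebras by a small ideal}, arXiv:2006.00132.
\bibitem{LP} H. Lin and N. C. Phillips, \textit{Approximate unitary equivalence of homomorphisms from $\OO_\infty$}, J. Reine Angew. Math. 464 (1995).
\bibitem{MP} J. Mingo and W. Phillips, \textit{Equivariant triviality theorems for Hilbert C$^*$-modules}, Proc. Amer. Math. Soc. 91 (1984).
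\bibitem{N1} N. Nawata, \textit{Finite group actions on certain stably projectionless C$^*$-algebras with the Rohlin property}, Trans. Amer. Math. Soc. 368 (2016).
\bibitem{N2} N. Nawata, \textit{Equivariant Kirchberg-Phillips type absorption for the Razak-Jacelon algebra}, arXiv:2109.13151.
\bibitem{N3} N. Nawata, \textit{$\W$-absorbing actions of finite groups on the Razak-Jacelon algebra}, arXiv:2410.11213.
\bibitem{O1} OpenAI, \textit{The trace cone classifies Razak-Jacelon stabilizations}, preprint, September 2026, github.com/openai/math.
\bibitem{O2} OpenAI, \textit{Nuclear dimension and Jiang-Su stability without elementary subquotients}, preprint, September 2026, github.com/openai/math.
\bibitem{O3} OpenAI, \textit{Equivariant Jiang-Su stability for amenable actions in the unital stably finite case}, preprint, October 2026, github.com/openai/math.
\bibitem{PS} M. Pagliero and G. Szab\'o, \textit{Classification of equivariantly $\OO_2$-stable amenable actions on nuclear C$^*$-algebras}, J. Funct. Anal. 288 (2025).
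\bibitem{Ph} N. C. Phillips, \textit{A classification theorem for nuclear purely infinite simple C$^*$-algebras}, Doc. Math. 5 (2000).
\bibitem{PW} N. C. Phillips and N. Weaver, \textit{The Calkin algebra has outer automorphisms}, Duke Math. J. 139 (2007).
\bibitem{Po} S. Popa, \textit{The relative Dixmier property for inclusions of von Neumann algebras of finite index}, Ann. Sci. \'Ecole Norm. Sup. 32 (1999).
\bibitem{R1} L. Robert, \textit{Classification of inductive limits of 1-dimensional NCCW complexes}, Adv. Math. 231 (2012).
\bibitem{R2} L. Robert, \textit{The cone of functionals on the Cuntz semigroup}, Math. Scand. 113 (2013).
\bibitem{Ro1} M. R{\o}rdam, \textit{Classification of nuclear, simple C$^*$-algebras}, Encyclopaedia Math. Sci. 126, Springer, 2002.
\bibitem{Ro2} M. R{\o}rdam, \textit{The stable and the real rank of $\Z$-absorbing C$^*$-algebras}, Internat. J. Math. 15 (2004).
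\bibitem{S} C. Schafhauser, \textit{KK-rigidity of simple nuclear C$^*$-algebras}, arXiv:2408.02745.
\bibitem{TWW} A. Tikuisis, S. White and W. Winter, \textit{Quasidiagonality of nuclear C$^*$-algebras}, Ann. of Math. 185 (2017).
\end{thebibliography}

\end{document}
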